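\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rt}{\widetilde{\mathbb{R}}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\HFh}{\widehat{HF}}
\newcommand{\s}{\mathfrak{s}}

\begin{document}
\thispagestyle{empty}
\title[The genus of a characteristic surface]{The genus of a characteristic surface.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth characteristic surfaces in a closed simply connected $4$-manifold obey the Whitney--Massey inequality up to an additive constant, solving the minimal genus problem for primitive classes in $m\CP\#n\CPb$, $m,n\geq 2$, up to a bounded error.
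\end{abstract}

\maketitle

The minimal genus problem asks for the least genus of a smooth surface representing a given homology class in a $4$-manifold. For characteristic classes it goes back to Kervaire--Milnor \cite{KM}, and even in connected sums of projective planes the known upper and lower bounds differ by a factor of two. Its non-orientable counterpart asks how far the Whitney--Massey inequality for surfaces in $S^4$ \cite{Massey} extends to other $4$-manifolds. For characteristic surfaces, one inequality closes the gap in both problems.

\section*{The problem.}

Everything is smooth. Let $X$ be a closed, oriented, simply connected $4$-manifold with signature $\sigma(X)=b^+(X)-b^-(X)$. Let $F\subset X$ be a closed connected surface, orientable or not. We write $e(F)$ for its normal Euler number and put $h(F)=2-\chi(F)$. The surface is \emph{characteristic} if its mod $2$ class is dual to $w_2(X)$. For $\xi\in H_2(X;\Z)$, let $g(\xi)$ be the least genus of a connected oriented surface representing $\xi$.

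Suppose that $X=M\#(S^2\times S^2)$ with $M$ indefinite. Wall \cite{Wall1,Wall2} proved that every primitive class which is not characteristic is represented by a sphere. He also proved that any two primitive characteristic classes of the same square are related by a diffeomorphism. So among primitive classes it remains to find $g(\xi)$, for characteristic $\xi$, as a function of $\xi^2$ (see \cite{Lawson} for a survey). Algebraic curves give $g(\xi)\leq |\xi^2|/4+O(1)$, while Furuta's $10/8$ theorem \cite{Furuta} gives $g(\xi)\geq|\xi^2|/8-O(1)$. The same argument with the $11/8$ conjecture would only raise $1/8$ to $3/16$.

For non-orientable characteristic surfaces, Levine, Ruberman and Strle \cite[\S10]{LRS} used Furuta's theorem to bound $|e(F)|$ by $10h(F)+O(1)$. Summing with standard projective planes reaches only $2h(F)+O(1)$. Chow and Freedman \cite{CF} recently showed that the coefficient $2$ is correct for surfaces that are null-homologous mod $2$. In that case there is a double branched cover, which a surface in a non-zero mod $2$ class does not have.

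\section*{The answer.}

\begin{thm}\label{main}
Every characteristic surface $F\subset X$ satisfies
\[ -2h(F)-8b^-(X)\ \leq\ e(F)-\sigma(X)\ \leq\ 2h(F)+8b^+(X). \]
\end{thm}

For $X=S^4$ this is the Whitney--Massey inequality. Wall's spheres show that nothing similar holds for arbitrary surfaces. When $b^+(X)\leq 8$ we also find the best constant.

\begin{thm}\label{sharp}
If $b^+(X)=3u+v$ with $u,v\in\{0,1,2\}$, then every characteristic surface $F\subset X$ satisfies
\[ e(F)-\sigma(X)\leq 2h(F)+16u+4v. \]
In $uK3\# v\CP$ equality is attained for every value $h(F)\geq 2v$.
\end{thm}

\begin{cor}\label{asym}
Let $X=M\#(S^2\times S^2)$ with $M$ indefinite. Primitive characteristic classes in $X$ satisfy $g(\xi)=|\xi^2|/4+O(1)$, where the error is bounded in terms of $X$ alone.
\end{cor}

\begin{cor}\label{exact}
Let $X=m\CP\#n\CPb$ with $m,n\geq2$, and let $\xi$ be a primitive characteristic class with $\xi^2-\sigma(X)=8j\geq0$. Then
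\[ 2j-2m\leq g(\xi)\leq\max\{j,\,2j-m\}. \]
If $m=2$, then $g(\xi)=\max\{j,2j-2\}$. If $m=3u+v$ with $u,v\in\{1,2\}$, and if $n>19u$ and $j\geq 2u+v$, then $g(\xi)=2j-4u-v$.
\end{cor}

The case $j<0$ follows by reversing orientation. In particular we obtain the exact minimal genus of every primitive class in $2\CP\#2\CPb$. We do not find the best constant when $b^+(X)>8$. Doing so for all $X$ would decide the $11/8$ conjecture, as one sees by taking $F$ to be an unknotted sphere in a spin manifold.

The upper bound in Theorem~\ref{main} is due to \cite{LRS} when $b^+(X)=0$. For orientable surfaces with $b^+(X)=1$, bounds of this strength come from studying the boundary of a tubular neighbourhood, as in \cite{OSabs,Strle}. These methods need the complement of the surface to be semidefinite. The known method for general $X$, which uses Yasuhara's connecting lemma \cite{Yasuhara}, removes handles or crosscaps one at a time until a sphere remains. Each step adds an $S^2\times S^2$ to $X$.

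Our strategy resembles that of Lobb's counterexample \cite{Lobb} to Batson's conjecture \cite{Batson}. Lobb saved a band by stopping at a non-trivial slice two-bridge knot, instead of simplifying all the way to the unknot. We stop at a sum of two-bridge knots which is slice in a blow-up of $X$, and this saves every one of the $S^2\times S^2$ summands. We cannot control which knot appears, but it is alternating, and that is enough. Passing to the trace of a knot follows \cite{Batson} and \cite{MMP}. The shape of the inequality was suggested by the involutive genus bounds of \cite{BKST,JZ}, which we do not use.

\section*{A slice knot.}

For a characteristic surface define the \emph{excess}
\[ \Delta(F)=e(F)-\sigma(X)-2h(F). \]
We shall use three operations, each of which keeps the surface characteristic.
\begin{enumerate}
\item Sum $F$ with a standard $\RP\subset S^4$ of normal Euler number $+2$. This makes $F$ non-orientable and preserves $\Delta$.
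\item Choose oriented coordinates $\mathbb{C}^2$ near a point of $F$ in which $F$ is a complex line, blow up, and replace $F$ by its proper transform. Both $e(F)$ and $\sigma(X)$ drop by one, so $\Delta$, $h$ and $b^+$ are preserved.
\item Sum $(X,F)$ with a non-singular cubic curve in $\CP$. This raises $b^+$ by one and raises $\Delta$ by $9-1-4=4$.
\end{enumerate}
Our convention for knot signatures is that $\sigma(T_{2,r})=-r+\operatorname{sgn}r$ for odd $r$.

\begin{lem}\label{slice}
Let $F\subset X$ be characteristic. Then $\Delta(F)$ is divisible by $4$. Moreover there are an alternating knot $J$, an odd integer $p$ greater than twice the genus of $J$, and a compact spin $4$-manifold $W$ with
\[ \partial W=S^3_p(J),\qquad b_1(W)=0,\qquad b^+(W)=b^+(X), \]
and
\begin{equation}\label{count}
-\sigma(W)-(p-1)-2\sigma(J)\geq\Delta(F).
\end{equation}
\end{lem}

\begin{proof}
By (1) we may assume that $F$ is non-orientable. Put $h=h(F)$ and choose disjoint one-sided curves $c_1,\dots,c_h\subset F$ whose complement is connected and planar. Push each $c_i$ off $F$ along a non-vanishing normal vector field. Since $X$ is simply connected, we obtain generically immersed discs $D_i$ with $\partial D_i=c_i$, normal to $F$ along their boundaries and transverse to $F$ in their interiors.

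Remove each double point of $\bigcup D_i$ by pushing it down \cite[\S2.5]{FQ}. That is, make a finger move of one sheet along an arc in the other sheet and across the boundary, at the cost of two new intersections with $F$. The discs are now embedded and disjoint. At each point where the interior of a disc meets $F$, choose oriented coordinates in which the two surfaces are the axes of $\mathbb{C}^2$, and apply (2). This separates their proper transforms. Keeping the same notation, we now have $D_i\cap F=c_i$.

Extend $D_i$ slightly past its boundary to a disc $D_i^+$, and let $B_i=D_i^+\times D^2$ be a thin tubular neighbourhood. After a small isotopy, $F$ meets the ball $B_i$ in a M\"obius band $M_i\subset c_i\times D^2$ which intersects each normal disc in a diameter. Its boundary lies on the Heegaard torus $c_i\times\partial D^2$ of $\partial B_i$, and is a torus knot $T_{2,r_i}$ for some odd $r_i$ of either sign. Pushing $M_i$ in the radial direction of $D_i^+$ gives a disjoint copy, which induces the torus framing $2r_i$ on the boundary. Relative to the Seifert framing, the normal Euler number is therefore $e(M_i)=-2r_i$. Hence
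\[ 2\sigma(T_{2,r_i})-e(M_i)=2\operatorname{sgn}r_i\geq-2. \]

Join the $B_i$ by neighbourhoods of $h-1$ arcs in $F$ to form a single ball $B$. Then $F\cap B$ is the boundary sum of the $M_i$. It is bounded by the alternating knot $K=T_{2,r_1}\#\cdots\#T_{2,r_h}$, and
\begin{equation}\label{GL}
2\sigma(K)-e(F\cap B)\geq-2h,\qquad e(F\cap B)\equiv 2h\pmod 4.
\end{equation}
The rest of $F$ is a slice disc for $K$ in the complement of $B$. The union of $B$ with a neighbourhood of this disc is the trace $T$ of surgery on $K$ with some framing $-p$, where
\begin{equation}\label{euler}
e(F)=e(F\cap B)-p.
\end{equation}
Applying (2) at a point of the disc raises $p$ by one and does not change $K$. So we may take $p$ to be odd and as large as we please.

The generator of $H_2(T;\Z)$ reduces mod $2$ to $[F]$, so it is characteristic in $X$. Thus $-p\equiv\sigma(X)\pmod 8$, which with \eqref{GL} and \eqref{euler} shows that $4$ divides $\Delta(F)$. Since $w_2(X)$ is dual to a class carried by $T$, the manifold $W=X\setminus\operatorname{int}T$ is spin. Its boundary is $-S^3_{-p}(K)=S^3_p(J)$, where $J$ is the mirror of $K$. The boundary is a rational homology sphere and $T$ is negative definite, so $b_1(W)=0$, $b^+(W)=b^+(X)$ and $\sigma(W)=\sigma(X)+1$. By \eqref{euler}, the left side of \eqref{count} equals
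\[ -\sigma(X)-p+2\sigma(K)=e(F)-\sigma(X)+2\sigma(K)-e(F\cap B), \]
and by \eqref{GL} this is at least $\Delta(F)$.
\end{proof}

\section*{The top of Floer homology.}

All Floer homology groups have integer coefficients. Let $\s$ be a spin structure on a rational homology sphere $Y$, and let $t$ be a rational number congruent mod $\Z$ to the gradings of $\HFh(Y,\s)$. We say that $(Y,\s)$ has \emph{height at most $t$} if $\HFh_i(Y,\s)=0$ for $i>t$ and $\HFh_t(Y,\s)$ is free.

\begin{lem}\label{height}
For $J$ and $p$ as in Lemma~\ref{slice}, the manifold $S^3_p(J)$ with its unique spin structure has height at most $(p-1)/4+\sigma(J)/2$.
\end{lem}

\begin{proof}
The spin structure is the spin$^c$ structure $[0]$. By the large surgery formula \cite[\S4]{OSknot}, its $\HFh$ is the homology of the subquotient $C\{\max(i,j)=0\}$ of $C=CFK^\infty(J)$, with gradings raised by $(p-1)/4$. Since $J$ is alternating, $\widehat{HFK}(J,A)$ is free and is supported in Maslov grading $A+\sigma(J)/2$ \cite[Theorem~1.3]{OSalt}.

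The associated graded homology of the subquotient has one copy of each $\widehat{HFK}(J,A)$. For $A\leq0$ it sits at $(i,j)=(0,A)$. For $A>0$ it sits at $(-A,0)$, with grading lowered by $2A$. In both cases its grading is $\sigma(J)/2-|A|$. So the homology of the subquotient vanishes above grading $\sigma(J)/2$, and in that grading it is a subgroup of a free group.
\end{proof}

Let $G=\mathrm{Pin}(2)$. Write $\Rt$ for the sign representation of $G/S^1=\Z/2$, write $\HH$ for the quaternions, and write $S^V$ for the one-point compactification of a representation $V$. We need three published results.

\smallskip
\noindent\textbf{(A)} \cite{Man1,Man2,Kh,Lin}
The Seiberg--Witten Floer spectrum of $(Y,\s)$ is a formal desuspension $\Sigma^{-\ell\Rt-\nu\HH}Z$, with $\ell\in\Z$ and $\nu\in\mathbb{Q}$. Here $Z$ is a pointed finite $G$-CW complex, its fixed set $Z^{S^1}$ is $G$-homotopy equivalent to $S^{\ell\Rt}$, and $G$ acts freely off $Z^{S^1}$. We may suspend $Z$ by $\Rt$ or $\HH$, raising $\ell$ or $\nu$ by one. Suppose that $(Y,\s)$ bounds a compact spin manifold $W$ with $b_1(W)=0$. Then $a=\nu-\sigma(W)/16$ is an integer, and after enough suspensions there is a pointed $G$-map
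\[ f\colon S^{(\ell-b^+(W))\Rt\,\oplus\, a\HH}\longrightarrow Z \]
which is a homotopy equivalence on $G$-fixed points.

\smallskip
\noindent\textbf{(B)} \cite{LM,KLT}
There are isomorphisms $\widetilde H_{i+\ell+4\nu}(Z;\Z)\cong\HFh_i(Y,\s)$. (The agreement of absolute gradings, which can be checked with mod $2$ coefficients, is due to \cite{CG,HR,Ramos}.)

\smallskip
\noindent\textbf{(C)} \cite{Furuta,HLSX}
Let $b,k\geq1$, and suppose that there is a pointed $G$-map
\[ S^{(\ell-b)\Rt\,\oplus\,(\mu+k)\HH}\longrightarrow S^{\ell\Rt\,\oplus\,\mu\HH} \]
which restricts to the standard inclusion on $S^1$-fixed points. Then $b\geq2k+1$. If $k\leq3$, then $b\geq3k$.

\begin{prop}\label{bound}
Let $(Y,\s)$ have height at most $t$, and let it bound a compact spin manifold $W$ with $b_1(W)=0$ and $b^+(W)\geq1$. Suppose that
\[ -\sigma(W)-4t\geq16k-4 \]
for an integer $k\geq1$. Then $b^+(W)\geq2k+1$, and if $k\leq3$ then $b^+(W)\geq3k$.
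\end{prop}

\begin{proof}
Take $Z$, $a$ and $f$ as in (A), and put $d=t+\ell+4\nu$ and $\mu=a-k$. These are integers, and after suspending we may assume that $d>\ell$ and $\mu>0$. The hypothesis says exactly that
\begin{equation}\label{dim}
\ell+4\mu\geq d-1.
\end{equation}
Let $S=S^{\ell\Rt\oplus\mu\HH}$. We claim that the map $Z^{S^1}\simeq S^{\ell\Rt}\subset S$ extends to a $G$-map $Z\to S$.

Let $\pi$ be any abelian group. By (B) and the universal coefficient theorem, $\widetilde H^i(Z;\pi)=0$ for $i>d$. As $d>\ell$, we also have $H^i(Z,Z^{S^1};\pi)=0$ for $i>d$. Put $P=Z/S^1$ and $P_0=Z^{S^1}$. The circle acts freely off $Z^{S^1}$, so there is a Gysin sequence
\[ H^{i+1}(Z,Z^{S^1};\pi)\longrightarrow H^{i}(P,P_0;\pi)\longrightarrow H^{i+2}(P,P_0;\pi). \]
For $i\geq d$ the second map is injective. Since $P$ is finite-dimensional, it follows that
\begin{equation}\label{van}
H^i(P,P_0;\pi)=0\quad\text{for } i\geq d.
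\end{equation}

The pair $(P,P_0)$ is a relative free $\Z/2$-CW complex. For a $\Z[\Z/2]$-module $\pi$, let $\mathcal H^i(\pi)$ be the cohomology of $\operatorname{Hom}_{\Z[\Z/2]}(C_*(P,P_0),\pi)$. Consider the exact sequence of modules
\[ 0\to\pi'\to\Z[\Z/2]\otimes\pi\to\pi\to0. \]
The middle term has $\mathcal H^i$ equal to $H^i(P,P_0;\pi)$. By \eqref{van}, therefore, $\mathcal H^i(\pi)$ injects into $\mathcal H^{i+1}(\pi')$ for $i\geq d$. Downward induction on $i$ gives $\mathcal H^i(\pi)=0$ for all $i\geq d$ and all modules $\pi$.

The obstructions to our extension lie in the groups $\mathcal H^{i+1}(\pi_i(S))$. If $i<\ell+4\mu$ then $\pi_i(S)=0$. Otherwise $i+1\geq d$ by \eqref{dim}. So all the obstructions vanish, which proves the claim.

Compose the extension with $f$, and write $b=b^+(W)$. On $S^1$-fixed points the composite is a $\Z/2$-map $S^{(\ell-b)\Rt}\to S^{\ell\Rt}$ which is the identity on the fixed set $S^0$. The free cells of the source have dimension less than $\ell$, so this map is equivariantly homotopic to the standard inclusion. Extend the homotopy to the whole source sphere and apply (C).
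\end{proof}

\section*{The inequality.}

The spin structure on the manifold $W$ of Lemma~\ref{slice} restricts to the unique spin structure on its boundary. By Lemma~\ref{height} we may take $4t=(p-1)+2\sigma(J)$, and then \eqref{count} reads $-\sigma(W)-4t\geq\Delta(F)$. So Proposition~\ref{bound} gives the following.
\begin{itemize}
\item[$(*)$] If $b^+(X)\geq1$ and $\Delta(F)\geq16k-4$ with $k\geq1$, then $b^+(X)\geq2k+1$. If also $k\leq3$, then $b^+(X)\geq3k$.
\end{itemize}
Recall too that $\Delta(F)$ is always a multiple of $4$.

\begin{proof}[Proof of Theorem~\ref{main}]
If $b^+(X)=2k$ is even and positive, then $(*)$ gives $\Delta(F)<16k-4$, and hence $\Delta(F)\leq8b^+(X)-8$. If $b^+(X)$ is odd, apply operation (3) once and use the even case to get $\Delta(F)\leq8b^+(X)-4$. If $b^+(X)=0$, apply it twice to get $\Delta(F)\leq0$. This proves the upper bound. Reversing the orientation of $X$ negates $e$ and $\sigma$ and exchanges $b^+$ with $b^-$, which gives the lower bound.
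\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Apply operation (3) exactly $2-v$ times, so that $b^+$ becomes $3u+2$. By $(*)$ with $k=u+1$ we have $\Delta(F)+4(2-v)<16u+12$. Thus $\Delta(F)\leq16u+4v$.

An unknotted sphere in $uK3$ is characteristic and has excess $16u$. Applying (3) to it $v$ times gives a surface with $h=2v$ and excess $16u+4v$. Operation (1) then realizes every larger value of $h$.
\end{proof}

\section*{Some surfaces.}

For $i\geq1$, the very ample class $(2i+1)H-(2i-1)E$ in the blown-up plane $\CP\#\CPb$ contains a non-singular connected curve $C_i$. The class is primitive and characteristic, its square is $8i$, and by adjunction $C_i$ has genus $2i-1$. An orientation-reversing diffeomorphism takes $C_i$ to a surface $C_{-i}$ of square $-8i$. Let $C_0$ be a sphere in the class $H-E$.

By Wall's theorem, an upper bound on $g(\xi)$ needs only one primitive characteristic surface of the right square.

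\begin{proof}[Proof of Corollary~\ref{asym}]
The lower bound is Theorem~\ref{main} with $h=2g(\xi)$. If $X$ has a primitive characteristic class, then $M$ is odd, and so $X\cong M\#\CP\#\CPb$ \cite{Wall2}. Fix an oriented characteristic surface $\Sigma\subset M$. The surfaces $\Sigma\#C_i$, for $i\in\Z$, are primitive and characteristic, and they realize every square congruent to $\sigma(X)$ mod $8$. The genus of $\Sigma\#C_i$ exceeds that of $\Sigma$ by at most $2|i|$, while its square is $\Sigma\cdot\Sigma+8i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{exact}]
The general lower bound is Theorem~\ref{main}. For $j<m$, take cubics in $j$ of the $\CP$ summands and lines in all the other summands. Their connected sum has genus $j$. For $j\geq m$, take $C_{j-m+1}$ in one copy of $\CP\#\CPb$, cubics in the other $m-1$ copies of $\CP$, and lines in the remaining copies of $\CPb$. Their connected sum has genus $2j-m$. In each case the class is primitive and characteristic, with square $\sigma(X)+8j$. These constructions need only $m,n\geq1$.

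If $m=2$, then Theorem~\ref{sharp} gives $g(\xi)\geq2j-2$. For $j=1$ the class is not represented by a sphere, since a characteristic sphere has $\xi^2\equiv\sigma(X)\pmod{16}$ \cite{KM}. So $g(\xi)=\max\{j,2j-2\}$.

In the last case, Theorem~\ref{sharp} gives $g(\xi)\geq2j-4u-v$. Since $K3\#\CP\cong4\CP\#19\CPb$ \cite{MM}, we have
\[ X\cong uK3\#\bigl(v\CP\#(n-19u)\CPb\bigr). \]
Apply the second construction in the bracketed summand, with $v$ in place of $m$ and $j-2u$ in place of $j$. The resulting surface is primitive and characteristic in $X$. It has square $\sigma(X)+8j$ and genus $2j-4u-v$.
\end{proof}

\end{document}
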